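\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{{\sf T}}
\newcommand{\xtr}{\xi_{tr}}

\title{Square-root bounds on commuting quantum graph parameters for graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphs of maximum degree $d$ can need order $d/\ln d$ colors, however large their girth. We show that in the commuting operator model of entanglement the answer drops to about $\sqrt d$. Every graph of maximum degree $d$ and girth at least $(\ln d)^2$ has tracial rank $O(\sqrt d)$ and commuting quantum chromatic number $O(\sqrt d\ln d)$. The first bound is optimal up to a constant factor and the second up to the logarithm. As a consequence, a random $d$-regular graph has tracial rank $\Theta(\sqrt d)$, and on such a graph no level of the tracial Lasserre hierarchy improves on the theta number by more than a constant factor. We obtain the required trace as a sum over planar diagrams and prove that it is positive in all degrees.
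\end{abstract}

\section{Introduction}

\subsection{Quantum graph parameters}

In the coloring game on a finite graph $G=(V,E)$, two players who cannot communicate each receive a vertex and each name one of $k$ colors. Equal vertices must get equal colors and adjacent vertices different ones. The least $k$ for which they can always win is $\chi(G)$ for classical players, $\chi_q(G)$ for players with finite dimensional entanglement~\cite{CMNSW}, and $\chi_{qc}(G)$ in the commuting operator model. By~\cite{PSSTW}, we have $\chi_{qc}(G)\le k$ exactly when some unital $C^*$-algebra with a tracial state contains projectors $E_v^c$ with
\[
\sum_{c\in[k]}E_v^c=1\quad(v\in V),\qquad E_u^cE_v^c=0\quad(uv\in E,\ c\in[k]).
\]
The fractional version of this parameter is the \emph{tracial rank} $\xtr(G)$, also from~\cite{PSSTW}. It is the infimum of $1/\rho$ over all families of projectors $P_v$, in a unital $C^*$-algebra with a tracial state $\tau$, such that
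\begin{equation}\label{eq:packing}
\tau(P_v)=\rho\quad(v\in V),\qquad P_uP_v=0\quad(uv\in E).
\end{equation}

Gribling, de Laat, and Laurent~\cite{GdLL} studied these parameters through tracial polynomial optimization. Their noncommutative Lasserre hierarchies $\xi_r^{\rm col}$ and $\xi_r^{\rm stab}$ start at the theta number and satisfy
\[
\vartheta(\overline G)\le\xi_r^{\rm col}(G)\le\xi_\infty^{\rm col}(G)=\xtr(G)\le\chi_{qc}(G),
\qquad
\frac{|V|}{\xtr(G)}\le\xi_\infty^{\rm stab}(G)\le\xi_r^{\rm stab}(G)\le\vartheta(G).
\]
With commuting variables the same hierarchies converge to the fractional chromatic number and to the stability number $\alpha(G)$. So each quantum parameter lies between a tractable semidefinite bound and a hard classical parameter. A basic question is which of the two it typically resembles.

Large gaps between $\chi$ and $\chi_q$ are known. They are exponential for Hadamard graphs~\cite{AHKS}, and Ciardo and Mottet~\cite{CM} recently found graphs with $\chi_q=3$ and arbitrarily large $\chi$. These examples are built from highly structured objects. For random graphs, Cameron, Montanaro, Newman, Severini, and Winter~\cite{CMNSW} asked for the likely value of $\chi_q$, and conjectured that it equals $\chi$. We answer the commuting operator version of their question for sparse random graphs, up to a logarithmic factor. The value turns out to be close to the theta number and far from $\chi$.

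\subsection{Graphs of large girth and random graphs}

Kim~\cite{Kim} proved that graphs of maximum degree $d$ and girth at least five have $\chi(G)\le(1+o(1))d/\ln d$. This order cannot be improved by raising the girth~\cite{Bol}. Our main result is a quantum counterpart of these facts.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every graph $G$ of maximum degree at most $d$, where $d\ge2$, and girth at least $g$ satisfies
\[
\xtr(G)\le C\,d^{1/2+C/\sqrt g}\qquad\text{and}\qquad\chi_{qc}(G)\le C\,d^{1/2+C/\sqrt g}\ln d .
\]
In particular, if $g\ge(\ln d)^2$, then $\xtr(G)=O(\sqrt d)$ and $\chi_{qc}(G)=O(\sqrt d\ln d)$.
\end{theorem}

No symmetry, regularity, or expansion is assumed. For random graphs the theta number gives a matching lower bound. We write a.a.s.\ for ``with probability tending to one as the number $n$ of vertices grows''.

\begin{corollary}\label{cor:regular}
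There is an absolute constant $C$ such that, for each fixed $d\ge3$, a random $d$-regular graph $G$ a.a.s.\ satisfies
\[
\frac{\sqrt d}{2}\le\vartheta(\overline G)\le\xtr(G)\le C\sqrt d,\qquad
\frac{n}{C\sqrt d}\le\xi_\infty^{\rm stab}(G)\le\vartheta(G)\le\frac{2n}{\sqrt d},
\]
and $\chi_{qc}(G)\le C\sqrt d\ln d$.
\end{corollary}

A random regular graph has girth at least $g$ with probability bounded away from zero~\cite{Wor}, so the order $\sqrt d$ in Theorem~\ref{thm:main} is best possible. For large $d$ the classical values are $\chi(G)\sim d/(2\ln d)$ and $\alpha(G)\sim2n\ln d/d$~\cite{FL}. Thus $k$ colors suffice for classical players up to degree about $2k\ln k$, and for commuting operator players up to degree $k^{2-o(1)}$. The latter is the scale at which the theta number starts to refute $k$-colorability~\cite{BKM}.

The same happens in the Erd\H os--R\'enyi model, where again $\chi(G)\sim d/(2\ln d)$~\cite{Luc}.

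\begin{corollary}\label{cor:ER}
Let $G=G(n,d/n)$ with $d\to\infty$ and $d=n^{o(1)}$. Then a.a.s.\ $\chi_{qc}(G)=d^{1/2+o(1)}$. If moreover $\ln d\le(\ln n)^{1/3}$, then a.a.s.\ $\xtr(G)=\Theta(\sqrt d)$ and $\chi_{qc}(G)=O(\sqrt d\ln d)$.
\end{corollary}

These results concern the commuting model only. We do not know whether our traces have finite dimensional approximations, which is not automatic by~\cite{JNVWY}, and we do not decide the conjecture of~\cite{CMNSW} for $\chi_q$. We also do not know whether the factor $\ln d$ is needed.

\subsection{Techniques}

To solve~\eqref{eq:packing} we write down all moments $\tau(P_{w_1}\cdots P_{w_r})$ explicitly. Our formula is a planar version of the pseudo-calibrated moments of Barak, Hopkins, Kelner, Kothari, Moitra, and Potechin~\cite{BHKKMP}. We also take from that paper the idea of factoring a moment matrix along extreme minimum vertex separators. Their method was adapted to sparse random graphs in~\cite{JPRTX,KPX}. With commuting variables it can only give positivity up to some finite degree, since the Lasserre hierarchy converges. Planar diagrams have two advantages: there are only exponentially many of each size, and their separators are linearly ordered. In Section~\ref{sec:trace} we use this to reduce positivity in all degrees to a norm bound for individual diagrams. Planar diagrams also underlie the traces of matrix models~\cite{GMS}, quantum isomorphism~\cite{MR}, and the operator solutions of linear systems obtained from small cancellation theory~\cite{SZ}.

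We prove the norm bound in Section~\ref{sec:norm}. A small diagram mapped to a graph of large girth folds onto a tree. Connectivity and Euler's formula then show that it can make only one free choice for every two vertices, which is the source of the square root. In Section~\ref{sec:color} we turn a solution of~\eqref{eq:packing} into a perfect strategy for the coloring game and deduce the corollaries.

\section{A trace from planar diagrams}\label{sec:trace}

In this section $V$ is any finite set, and $f$ is a \emph{kernel} on $V$, by which we mean a symmetric matrix with entries in $[-1,1]$ and with $f(v,v)=-1$ for all $v$. Norms of matrices are operator norms.

\subsection{Diagrams and moments}

\begin{definition}
An \emph{$r$-diagram} is a finite simple graph $D$ with a sequence $t_1,\dots,t_r$ of vertices, not necessarily distinct, called \emph{terminals}. The other vertices are \emph{internal}. We require:
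\begin{itemize}
\item[(D1)] $D$ can be drawn inside a disc, together with curves (\emph{legs}) joining $t_1,\dots,t_r$ to $r$ distinct boundary points in this cyclic order, without any crossings;
\item[(D2)] every nonempty set of internal vertices has at least three neighbors outside that set.
\end{itemize}
\end{definition}

We write $|D|$ for the number of vertices. Isomorphisms are required to respect the sequence of terminals. Every sum over diagrams runs over isomorphism classes and carries a weight $1/|\mathrm{Aut}(D)|$, which we omit from the notation.

By (D2), each component of $D$ contains a terminal. Hence a drawing of $D$ with its legs and the boundary circle is a connected rooted planar map with at most $3|D|+2r$ edges. By~\cite{Tut} there are therefore at most $2^{O(v+r)}$ $r$-diagrams with $v$ vertices.

For $w\in V^r$ put
\[
[D](w)=\sum_{\substack{\varphi\colon V(D)\to V\\ \varphi(t_i)=w_i\ (i\in[r])}}\ \prod_{ab\in E(D)}f(\varphi(a),\varphi(b)).
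\]
We call $\varphi(a)$ the \emph{value} of $a$. A \emph{$(p,q)$-diagram} is a $(p+q)$-diagram drawn in a rectangle, with $p$ legs going to the top and $q$ to the bottom, both numbered from left to right. Its top terminals are \emph{inputs}, its bottom terminals are \emph{outputs}, and we view $[D]$ as a matrix indexed by $V^p\times V^q$.

An $(s,s)$-diagram is \emph{linked} if it has $s$ vertex-disjoint paths from the inputs to the outputs. We fix such paths and call them \emph{strands}. By planarity, the $i$th strand joins the $i$th input to the $i$th output. A strand is \emph{closed} if it is a single vertex, and \emph{open} otherwise.

\begin{proposition}\label{prop:criterion}
There is an absolute constant $C_0$ with the following property. Let $\theta,\Lambda\ge1$ and assume that
\begin{itemize}
\item[(i)] for each $r$ there is a $c_r$ with $|[D](w)|\le c_r(\theta\Lambda)^{|D|}$ for all $r$-diagrams $D$ and all $w$;
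\item[(ii)] $\|[Q]\|\le\theta^{|Q|}\Lambda^{|Q|-s}$ for every linked diagram $Q$ with $s$ strands.
\end{itemize}
Then some von Neumann algebra with a faithful normal tracial state contains projectors $P_v$ of trace $\rho=1/(C_0\theta^4\Lambda)$ such that $P_uP_v=0$ whenever $u\neq v$ and $f(u,v)=-1$.
\end{proposition}

The proof takes up the rest of this section. Define a linear form on the polynomials in noncommuting symmetric variables $x_v$ by
\begin{equation}\label{eq:L}
L(x_{w_1}\cdots x_{w_r})=\sum_{D\ r\text{-diagram}}\rho^{|D|}\,[D](w).
\end{equation}
If $C_0$ is large, the series converges absolutely by (i). Rotating and reflecting the disc shows that $L$ is tracial and symmetric. A diagram with at most two terminals has no internal vertices, so $L(1)=1$ and $L(x_v)=\rho$.

An edge between two distinct consecutive terminals $t_i,t_{i+1}$ can always be added or removed. Indeed, it can be drawn alongside their legs, and it affects neither (D2) nor the automorphisms. Pairing diagrams in this way shows that the terms of~\eqref{eq:L} with $t_i\ne t_{i+1}$ add up to a multiple of $1+f(w_i,w_{i+1})$. The terms with $t_i=t_{i+1}$ vanish if $w_i\ne w_{i+1}$, and otherwise they add up to the moment of the word with $w_{i+1}$ deleted. Hence $L$ vanishes on the ideal generated by the polynomials $x_v^2-x_v$ and the monomials $x_ux_v$ with $u\ne v$ and $f(u,v)=-1$.

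It remains to show that $L(p^*p)\ge0$ for every real polynomial $p$. Given this, the variables act as projectors in the GNS representation of $L$, and they generate the required von Neumann algebra.

\subsection{Factoring the moment matrix}

A \emph{separation} of a $(p,q)$-diagram is a pair $(A,B)$ of sets covering its vertices such that $A$ contains the inputs, $B$ contains the outputs, and no edge joins $A\setminus B$ to $B\setminus A$. Its \emph{order} is $|A\cap B|$. We call a $(p,s)$-diagram $K$ \emph{tight} if its outputs form a set $S$ of $s$ pairwise nonadjacent vertices and $(V(K),S)$ is its only separation of order at most $s$. By Menger's theorem, a tight diagram has $s$ disjoint paths from the inputs to $S$.

\begin{lemma}\label{lem:factor}
The $(p,q)$-diagrams $D$ correspond bijectively to the triples $(K,Q,K')$ where, for some $s\ge0$, $K$ is a tight $(p,s)$-diagram, $Q$ is a linked $(s,s)$-diagram, and $K'$ is a tight $(q,s)$-diagram. Here $D$ arises by identifying the outputs of $K$ with the inputs of $Q$, and the outputs of $K'$ with the outputs of $Q$. The automorphism group of $D$ is the product of those of the three parts.
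\end{lemma}

\begin{proof}
Let $s$ be the minimum order of a separation of $D$. For separations $(A_1,B_1)$ and $(A_2,B_2)$, the pairs $(A_1\cap A_2,B_1\cup B_2)$ and $(A_1\cup A_2,B_1\cap B_2)$ are separations with the same sum of orders. So among the separations of order $s$ there is a unique one $(A,B)$ with $A$ smallest and $B$ largest, and a unique one $(A',B')$ with $A'$ largest and $B'$ smallest. Put $S=A\cap B$ and $S'=A'\cap B'$. Let $K$ be $D[A]$ without the edges inside $S$, let $Q=D[B\cap A']$, and let $K'$ be $D[B']$ without the edges inside $S'$. These graphs partition the edges of $D$.

Choose $s$ disjoint paths from the inputs to the outputs, and extend each by a leg at both ends. Each path meets $S$ once and $S'$ once, and it meets $S$ no later than $S'$. In a drawing the paths are ordered from left to right, which orders $S$ and $S'$. The portions of the paths outside a part serve as legs for that part, so the parts satisfy (D1). No other order of $S$ makes $K$ satisfy (D1), since the portions inside $K$ cannot cross in any drawing. The same holds for $S'$. Internal vertices of a part are internal in $D$ and keep their neighbors, which gives (D2).

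Clearly $Q$ is linked. A separation $(A_1,B_1)$ of $K$ of order at most $s$ gives the separation $(A_1,B_1\cup B)$ of $D$ of the same order, so $A_1=A$ and $B_1=S$. Thus $K$ is tight, and so is $K'$ when turned upside down.

Conversely, glue a triple to a graph $D$, and let $S,S'$ be the inputs and outputs of $Q$. Then $D$ is simple, and stacking the drawings gives (D1). Concatenation gives $s$ disjoint paths from the inputs to the outputs of $D$. Suppose that (D2) fails for a set $U$, which we may take to be connected. As the parts satisfy (D2), the set $U$ meets $S\cup S'$, say in $z\in S$. The path through $z$ starts and ends outside $U$. So it contains an outside neighbor $a$ of $U$ before $z$ and another one $b$ after $z$, and $U$ has no further outside neighbors. Now $a\in V(K)\setminus S$ and $b\notin V(K)$. Therefore $(S\setminus\{z\})\cup\{a\}$ meets every path in $K$ from the inputs to $S$, which contradicts tightness.

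So $D$ is a diagram, and $(V(K),V(Q)\cup V(K'))$ is a separation of minimum order. A separation of order $s$ with a smaller first set would restrict to a separation of $K$, against tightness. The same applies to $K'$. Hence the two constructions are mutually inverse. The decomposition and the orders of $S,S'$ are canonical, which gives the claim on automorphisms.
\end{proof}

For a word $w$ of length $p$ and for $z\in V^s$, put
\[
\Phi_s(w,z)=\sum_{K\text{ tight }(p,s)\text{-diagram}}\rho^{|K|-s}[K](w,z),
\qquad
Z_s=\sum_{Q\text{ linked }(s,s)\text{-diagram}}\rho^{|Q|-s}[Q].
\]
These series converge absolutely, and $\Phi_s(w,\cdot)=0$ for $s>p$. Writing $x_w=x_{w_1}\cdots x_{w_p}$, Lemma~\ref{lem:factor} gives
\[
L(x_w^*x_{w'})=\sum_{s\ge0}\rho^s\,(\Phi_sZ_s\Phi_s^\T)(w,w').
\]
Proposition~\ref{prop:criterion} therefore follows from the next lemma.

\subsection{Positivity}

\begin{lemma}
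If $C_0$ is large enough, then $Z_s\succeq0$ for all $s$.
\end{lemma}

\begin{proof}
For a linked diagram $Q$, let $N(Q)$ be $|Q|$ minus the number of strands. The two legs of a closed strand cut the rectangle in two. They split $Q$ into two linked diagrams that share only this vertex. The splitting does not depend on the drawing, since by (D2) every component left after deleting the vertex contains a terminal. Conversely, any two such diagrams can be glued. Under this operation $N$ is additive and automorphism groups multiply.

A \emph{segment} of width $\ell$ is a linked diagram with $\ell$ consecutive open strands, possibly one closed strand on their left, possibly one on their right, and no other strands. For $u,v\in V\cup\{\varnothing\}$ let $\Gamma_\ell(u,v)$ be the sum of $\rho^{N(Q)}[Q]$ over the segments of width $\ell$, with the left and right closed strands given the values $u$ and $v$. The symbol $\varnothing$ means that the closed strand is absent. This is a symmetric matrix indexed by $V^\ell$.

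Put $W(u,v)=1+f(u,v)$, and $W(u,v)=1$ if an argument is $\varnothing$. Let $W_\ell(u,v)$ be the diagonal matrix with entries
\[
W(u,z_1)W(z_1,z_2)\cdots W(z_\ell,v)\in[0,2^{\ell+1}]\qquad(z\in V^\ell).
\]
We have $\Gamma_0(u,v)=W_0(u,v)=W(u,v)$. For $\ell\ge1$, sum first over the presence of the edges between consecutive inputs and between consecutive outputs. This gives $\Gamma_\ell=W_\ell\Gamma_\ell'W_\ell$, where $\Gamma'_\ell$ is the sum over the segments without such edges. A segment of width $\ell\ge1$ has $N(Q)\ge\ell$ and $|Q|\le N(Q)+\ell+2\le4N(Q)$. So (ii) gives, for large $C_0$,
\[
\|\Gamma_\ell'(u,v)\|\le\sum_{N\ge\ell}2^{O(N)}(\rho\theta^4\Lambda)^N\le20^{-\ell},
\]
and consequently
\begin{equation}\label{eq:segment}
\Gamma_\ell(u,v)\succeq-2\cdot10^{-\ell}\,W_\ell(u,v)\qquad(\ell\ge1).
\end{equation}

Set $Z_s(\varnothing)=Z_s$. For $v\in V$ define $Z_s(v)$ in the same way, but with one extra closed strand of value $v$ on the right. Then $Z_0(v)=1$. Splitting at the last closed strand among the first $s$ strands, if there is one, yields
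\begin{equation}\label{eq:recursion}
Z_s(v)=\sum_{\ell=0}^{s-1}\ \sum_{u\in V}Z_{s-1-\ell}(u)\otimes e_ue_u^\T\otimes\Gamma_\ell(u,v)\ +\ \Gamma_s(\varnothing,v).
\end{equation}
For $0\le\ell\le s$, let $Z_{s,\ell}(v)$ be the part of~\eqref{eq:recursion} involving $\Gamma_\ell$, with $\Gamma_\ell$ replaced by $W_\ell$. We show by induction on $s\geq1$ that
\[
Z_s(v)\succeq\tfrac12Z_{s,0}(v)\succeq0\qquad(v\in V\cup\{\varnothing\}).
\]
By induction all factors $Z_{s-1-\ell}(u)$ in~\eqref{eq:recursion} are positive semidefinite, so $Z_{s,0}(v)\succeq0$. The induction hypothesis also gives $Z_{s,\ell}(v)\succeq\frac12Z_{s,\ell+1}(v)$ for $\ell\le s-2$, while $Z_{s,s-1}(v)=Z_{s,s}(v)$. Thus $Z_{s,\ell}(v)\preceq2^\ell Z_{s,0}(v)$ for all $\ell$. With~\eqref{eq:segment} we obtain
\[
Z_s(v)\succeq\Big(1-2\sum_{\ell\ge1}5^{-\ell}\Big)Z_{s,0}(v)=\tfrac12Z_{s,0}(v).\qedhere
\]
\end{proof}

\section{Bounding the tracial rank}\label{sec:norm}

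Let $G$ be as in Theorem~\ref{thm:main}. Since $\chi(G)\le d+1$, we may assume that $g$ exceeds a large absolute constant.

\subsection{Choice of the kernel}

Attach $\deg(v)$ new leaves to every vertex $v$ of $G$, and call the resulting graph $G^+$. It has girth at least $g$ and maximum degree at most $\Delta=2d$. In this section $V$ denotes the vertex set of $G^+$. Let $M$ be the signed adjacency matrix with entry $-1$ on the old edges and $+1$ on the new ones. Each row of $M$ sums to $0$ or $1$. Put
\[
\Lambda=2\Delta^{1/2+1/\sqrt g},\qquad\eta=\Lambda^{-300},
\]
so that $4\le\Lambda\le\Delta^2$ and $\Delta+1\le\Lambda^2$.

\begin{lemma}\label{lem:kernel}
There is a symmetric matrix $F$, vanishing on the diagonal and on the edges of $G^+$, such that each row of $F$ has Euclidean norm at most $\eta$, $\|F\|\le\Lambda^2$, and $\|M-I+F\|\le2\Lambda$.
\end{lemma}

\begin{proof}
Let $M'$ be the part of the spectral decomposition of $M$ with eigenvalues outside $[-\Lambda,\Lambda]$. Choose an integer $k$ with $g/3\le k<g/2$. A closed walk of length $2k$ in $G^+$ traces out a tree. Half of its steps move away from the starting point, and the other steps are then determined. So $(M^{2k})_{uu}\le(4\Delta)^k$, and for large $g$
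\[
(M'^2)_{uu}\le\Lambda^{2-2k}(M^{2k})_{uu}\le\Lambda^2\Delta^{-2k/\sqrt g}\le\eta^2 .
\]
Obtain $F$ from $-M'$ by setting the diagonal and the entries on edges to zero. Then $\|F+M'\|\le(\Delta+1)\eta\le1$. The claims follow since $\|M'\|\le\Delta$ and $\|M-M'\|\le\Lambda$.
\end{proof}

The matrix $f=M-I+F$ is a kernel, and it equals $-1$ on the edges of $G$. We will show the following.

\begin{proposition}\label{prop:norm}
The kernel $f$ satisfies conditions (i) and (ii) of Proposition~\ref{prop:criterion} with $\theta=10^3\Lambda^{C_1/\sqrt g}$, for an absolute constant $C_1$.
\end{proposition}

Together the two propositions give a solution of~\eqref{eq:packing} with $1/\rho=C_0\theta^4\Lambda\le Cd^{1/2+C/\sqrt g}$. This proves the first inequality of Theorem~\ref{thm:main}.

The quantity $[D]$ is a product, or tensor product, over the components of $D$, so it is enough to bound it for connected diagrams. A linked diagram with one strand is a vertex or an edge, and then (ii) follows from $\|f\|\le2\Lambda$. We treat the remaining cases together. From now on $D$ is a connected diagram, some of whose vertices are \emph{marked}, and one of the following holds:
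\begin{itemize}
\item[(a)] $D$ is linked and has at least two strands;
\item[(b)] every terminal of $D$ is marked, and we regard it as an input, an output, and a closed strand.
\end{itemize}
In case (b) we view $[D]$ as a diagonal matrix, indexed by the values of the terminals.

\subsection{Diagrams folded onto trees}

A \emph{region} is a connected subgraph $R$ of $D$ in which every vertex incident with an edge outside $R$ is marked. It comes with two roots: a \emph{source}, which is an input or a marked vertex, and a \emph{sink}, which is an output or a marked vertex. Let $b(R)$ be the number of marked vertices of $R$. Let $s(R)$ be the number of strands that lie in $R$ and have no marked vertex.

Suppose that the vertices of $R$ are partitioned into classes and that the quotient graph $\Theta$, ignoring loops and multiplicities, is a tree. Let $H$ be the smallest subtree containing the classes of the source and of the inputs in $R$. Define $H'$ in the same way from the sink and the outputs. A \emph{free leaf} is a leaf of $\Theta$ whose class is a single unmarked internal vertex. We call it even or odd according to the degree of that vertex in $D$. Let $O$ be the set of odd free leaves.

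\begin{lemma}\label{lem:tree}
We have $2|\Theta|-|H|-|H'|-|O|\le|R|-s(R)+19\,b(R)$.
\end{lemma}

\begin{proof}
Free leaves lie outside $H\cup H'$. Since internal vertices have degree at least three, no two free leaves are adjacent. Let $\alpha$ be a class that is not a free leaf. Let $e(\alpha)$ be the number of even free leaves adjacent to it, and $t(\alpha)$ the number of strands counted by $s(R)$ that meet it. Put
\[
\mu(\alpha)=|\alpha|-e(\alpha),\qquad c(\alpha)=\mathbf 1_{\alpha\notin H}+\mathbf 1_{\alpha\notin H'} .
\]
An odd free leaf contributes $1$ to the left side of the lemma and an even one contributes $2$. So we must prove
\begin{equation}\label{eq:charge}
\sum_\alpha\big(\mu(\alpha)-c(\alpha)\big)\ge s(R)-19\,b(R),
\end{equation}
where the sum is over the classes other than free leaves.

We first show that
\begin{equation}\label{eq:euler}
\mu(\alpha)\ge\min\{|\alpha|,2\}\qquad\text{and}\qquad\mu(\alpha)\ge t(\alpha).
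\end{equation}
The even free leaves at $\alpha$ and the vertices of $\alpha$ form a simple planar bipartite graph, in which each of these leaves has degree at least four. If $e(\alpha)\ge1$, Euler's formula gives $4e(\alpha)\le2(e(\alpha)+|\alpha|)-4$. This proves the first inequality. Now add one vertex above the rectangle and one below it. For each of the $t(\alpha)$ strands, join the upper vertex to the first vertex of $\alpha$ on the strand and the lower vertex to the last one, following the legs and the strand. These routes avoid the free leaves at $\alpha$, which are internal and have all their neighbors in $\alpha$. The graph stays simple, planar, and bipartite. Hence $4e(\alpha)+2t(\alpha)\le2(e(\alpha)+2+|\alpha|)-4$, which is the second inequality.

If $H\cap H'\ne\emptyset$, then every walk in $\Theta$ from $H$ to $H'$ meets $H\cap H'$. By~\eqref{eq:euler} the classes in $H\cap H'$ then contribute at least $s(R)$ to the sum in~\eqref{eq:charge}. Otherwise every such walk meets both ends of the path that connects $H$ to $H'$. These two classes contribute at least $2\max\{s(R),1\}-2$. This is at least $s(R)$, except that we lose one unit when $s(R)=1$.

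Every other term of the sum is nonnegative unless $\alpha$ is a single vertex outside $H\cup H'$. We call such a class \emph{exceptional}; it contributes $-1$. Let $\Pi$ be the set of classes containing a root or a marked vertex. An exceptional class $\alpha\notin\Pi$ is an unmarked internal vertex, so it is not a leaf of $\Theta$. By (D2), each component of $\Theta-\alpha$ contains a marked vertex or a terminal. If it contains a terminal, then it contains all of $H$ or all of $H'$, and hence a root. So $\alpha$ separates two members of $\Pi$.

Suppose that $b(R)=0$. Then $R=D$, we are in case (a), and $s(R)\ge2$. An exceptional vertex would separate $H$ from $H'$ and lie on all strands. So there is none, and~\eqref{eq:charge} holds.

Suppose that $b(R)\ge1$. All exceptional classes lie in the smallest subtree containing $\Pi$. Delete from this subtree the members of $\Pi$ and its nodes of degree at least three. At most $2|\Pi|$ nodes are deleted and at most $2|\Pi|$ paths remain. Assume that one of the paths contains exceptional classes $\alpha_1,\alpha_2,\alpha_3$ in this order. The component of $\Theta-\alpha_1-\alpha_3$ containing $\alpha_2$ avoids $\Pi$, and thus it also avoids $H$ and $H'$. Its classes form a set of internal vertices with only two outside neighbors in $D$, contradicting (D2). Hence there are at most $6|\Pi|\le6(b(R)+2)\le18\,b(R)$ exceptional classes. With the one unit possibly lost above, this gives~\eqref{eq:charge}.
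\end{proof}

\subsection{The norm bound}

We use two standard facts. The first is the planar division theorem~\cite{Fre}. For every $K$ larger than an absolute constant, the edges of a planar graph on $v$ vertices can be partitioned into subgraphs with at most $K$ vertices each, such that the vertices shared between subgraphs number $O(v/\sqrt K)$, counted with multiplicity. By passing to components we may take the subgraphs to be connected. The second fact is the existence of $st$-numberings~\cite{LEC}. Given an edge of a $2$-connected graph, the vertices can be ordered so that the ends of this edge come first and last, and every other vertex has an earlier and a later neighbor.

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
Let $D$ be as in (a) or (b), with $s$ strands, and initially with no marks except the terminals in case (b). Expand $f=(M-I)+F$ on each edge, and fix one of the $2^{|E(D)|}$ terms. Call an edge \emph{short} if it carries $M-I$ and \emph{long} if it carries $F$, and let $m$ be the number of long edges. The components formed by the short edges, including single vertices, are the \emph{clusters}.

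Divide each cluster into connected subgraphs with at most $K=\lfloor g/3\rfloor$ vertices. Mark the shared vertices and the ends of the long edges. These subgraphs will be our regions, and
\begin{equation}\label{eq:marks}
b:=\sum_Rb(R)\le2m+r_0+O(|D|/\sqrt g),
\end{equation}
where $r_0=0$ in case (a) and $r_0$ is the number of terminals in case (b).

\medskip\noindent\emph{Step 1: one cluster.}
Let $\mathcal C$ be a cluster. Choose a source $o$ of $\mathcal C$ that is an input or is marked, and a sink $o'$ that is an output or is marked. Let $X$ consist of $o$ and the inputs in $\mathcal C$, and $Y$ of $o'$ and the outputs in $\mathcal C$. Let the \emph{multiplier} $\Psi(\varphi)$ be a matrix of fixed size that depends only on the values of the marked vertices. We claim that
\[
T_{\mathcal C}=\sum_{\varphi\colon V(\mathcal C)\to V}\ \prod_{ab\text{ short in }\mathcal C}(M-I)(\varphi(a),\varphi(b))\ \ e_{\varphi|_X}e_{\varphi|_Y}^\T\otimes\Psi(\varphi)
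\]
satisfies
\begin{equation}\label{eq:cluster}
\|T_{\mathcal C}\|\le\max_\varphi\|\Psi(\varphi)\|\prod_{R\subseteq\mathcal C}5^{|E(R)|}\Lambda^{|R|-s(R)+19b(R)} .
\end{equation}

List the regions of $\mathcal C$ so that the first contains $o$ and each later one shares a vertex with an earlier one. Take $o$, respectively such a shared vertex, as the source of the region. Choose the sinks from a second such list, starting at $o'$.

Only maps $\varphi$ that send the ends of each short edge to equal or adjacent vertices of $G^+$ contribute. Such a map sends a region $R$ into the ball of radius $K$ around the value of its source, and this ball induces a tree. Call the path in this tree between the values of the two roots the \emph{spine}. For $z\in R$, let $h(z)$ be the distance from $\varphi(z)$ to the spine. Let $p(z)$ be the position of the nearest spine vertex, counted from the source. The pair of functions $(p,h)$ is the \emph{type} of $\varphi$ on $R$. It is $(0,0)$ at the source, and along an edge it changes by $(0,0)$, $(\pm1,0)$, or $(0,\pm1)$. So there are at most $5^{|E(R)|}$ types.

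Fix a type for every region. Put two vertices of $R$ in the same class if they have the same pair $(p,h)=(i,j)$, and either $j=0$ or they are joined by a path in $R$ on which $h\ge j$. Every $\varphi$ of the given type is constant on classes. The classes with $h=0$ form a path between the classes of the roots. Each class with $h=j\ge1$ is adjacent to exactly one class with $h=j-1$, and to no other class with $h=j$. Thus the quotient $\Theta$ is a tree. Moreover, $\varphi$ maps each path of $\Theta$ that starts at the class of a root to a path of $G^+$. This image has length less than $g/2$, so it is determined by its ends. Consequently the values of the source and of the inputs in $R$ determine $\varphi$ on $H$, and those of the sink and of the outputs determine $\varphi$ on $H'$.

Sum first over the values of the odd free leaves, keeping all other values fixed. These sums are independent of one another and do not affect $\Psi$. If the class adjacent to such a leaf has value $u$, then the leaf ranges over all neighbors $v$ of $u$ in $G^+$, with at most two exceptions. As its degree is odd, its weight is $M(u,v)$. Each sum therefore has absolute value at most $3\le\Lambda$.

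Now count the possibilities for the other values. Given $\varphi|_X$, go through the regions in the first list. In each one the values on $H$ are known, and each remaining class has at most $\Delta\le\Lambda^2$ options. This gives at most $\prod_R\Lambda^{2(|\Theta|-|H|-|O|)}$ possibilities. Given $\varphi|_Y$, the second list gives the same bound with $H'$ for $H$. The norm of a block matrix is at most the geometric mean of the largest row sum and the largest column sum of the norms of its blocks. Hence the chosen types contribute a matrix of norm at most
\[
\max_\varphi\|\Psi(\varphi)\|\prod_R\Lambda^{2|\Theta|-|H|-|H'|-|O|}.
\]
Lemma~\ref{lem:tree} and summation over the types give~\eqref{eq:cluster}.

\medskip\noindent\emph{Step 2: joining the clusters.}
A long edge within one cluster is a scalar factor of size at most $\eta$, which we put in the multiplier. Form a multigraph whose nodes are the clusters and whose edges are the other long edges. Add two adjacent nodes, \emph{top} and \emph{bottom}. Join top to the clusters that contain inputs, and bottom to those that contain outputs. By (D2) no long edge is a bridge. Each cluster with a terminal lies on a path from top to bottom, so it belongs to the $2$-connected block containing these two nodes. Root the tree of blocks at this block. The \emph{home} of a cluster is the block closest to the root that contains it.

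Orient the root block by an $st$-numbering from top to bottom. Any other block is attached to its parent at a cluster $\mathcal C$. Choose an edge $\mathcal C\mathcal C'$ of that block, orient the block by an $st$-numbering from $\mathcal C$ to $\mathcal C'$, and reverse the chosen edge. Now, within its home, every cluster without inputs has an incoming long edge, and every cluster without outputs has an outgoing one.

As the source of a cluster take an input if there is one. Otherwise take the end of one incoming edge in its home, and call that edge \emph{special} at this end. Choose sinks in the same way, using outputs and outgoing edges.

Give each oriented long edge $ab$ its own tensor factor $\R^V$, and write its weight as $e_{\varphi(a)}^\T Fe_{\varphi(b)}$. At a special end, the unit vector is the source or sink index of $T_{\mathcal C}$. At any other end we put the unit vector in the multiplier. If an edge is special at both ends, then $F$ stands between two cluster matrices and costs a factor $\|F\|\le\Lambda^2$. Otherwise we absorb $F$ into the multiplier at an end that is not special. There it becomes a row or column of $F$, and costs a factor at most $\eta$.

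Evaluate the blocks from the leaves to the root. Consider a block attached at $\mathcal C$, and fix the values of the marked vertices of $\mathcal C$. Multiplying the matrices of its other clusters in the order of the $st$-numbering, each tensored with identities, gives a scalar. We put this scalar in the multiplier of $\mathcal C$. In the root block the corresponding product is the chosen term of $[D]$. Let $m'$ be the number of long edges that are not special at both ends. By~\eqref{eq:cluster}, the term has norm at most
\begin{equation}\label{eq:term}
5^{|E(D)|}\Lambda^{2m}\eta^{m'}\prod_R\Lambda^{|R|-s(R)+19b(R)}\le5^{|E(D)|}\Lambda^{2m}\eta^{m'}\Lambda^{|D|-s+21b}.
\end{equation}
Here we used $\sum_R|R|\le|D|+b$, and $\sum_Rs(R)\ge s-b$, which holds because a strand without marks lies in a single region.

\medskip\noindent\emph{Step 3: counting long edges.}
Let $\deg(\mathcal C)$ be the number of ends of long edges in $\mathcal C$, and let $\omega(\mathcal C)\in\{0,1,2\}$ be the number of special ones. Then $2m'\ge\sum_{\mathcal C}(\deg(\mathcal C)-\omega(\mathcal C))$. If $\omega(\mathcal C)=2$, then $\mathcal C$ has no terminals and $\deg(\mathcal C)\ge3$ by (D2). So $\deg(\mathcal C)-\omega(\mathcal C)\ge\deg(\mathcal C)/3$ unless $\deg(\mathcal C)=\omega(\mathcal C)=1$.

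Clusters of the latter kind occur only in case (a), and no edge joins two of them. Otherwise these would be the only clusters, one holding the inputs and the other the outputs, and all strands would use that edge. Hence each long edge has an end in a cluster of the former kind, and $m'\ge m/6$.

It follows that $\Lambda^{44m}\eta^{m'}\le1$. Insert~\eqref{eq:marks} in~\eqref{eq:term}, sum over the $2^{|E(D)|}$ terms, and use $|E(D)|\le3|D|$. We get
\[
\|[D]\|\le\theta^{|D|}\Lambda^{|D|-s+21r_0}.
\]
In case (a) this is (ii). In case (b) it gives (i) with $c_r=\Lambda^{21r}$.
\end{proof}

\section{Bounding the commuting quantum chromatic number}\label{sec:color}

\subsection{From the tracial rank to perfect strategies}

Independent copies of a solution of~\eqref{eq:packing} color all but a tiny part of the space at each vertex. We color the remainder exactly, by superposing it with parts that already have a color. The Fourier step is modeled on the colorings in~\cite{AHKS,CMNSW}. The coefficients come from the usual local vector coloring of a triangle-free graph; see~\cite{CKLMST}. The next result completes the proof of Theorem~\ref{thm:main}.

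\begin{proposition}\label{prop:color}
Let $G=(V,E)$ be triangle-free with maximum degree at most $d$, where $d\ge2$. If~\eqref{eq:packing} has a solution in a von Neumann algebra $\mathcal A$ with a faithful normal tracial state, then $\chi_{qc}(G)=O(\rho^{-1}\ln d+\sqrt d)$.
\end{proposition}

\begin{proof}
Put $J=\lceil40\sqrt d\rceil$. There are maps $\gamma_1,\dots,\gamma_J\colon V\to\{1,2\}$ such that
\[
m_{uv}:=|\{i:\gamma_i(u)\ne\gamma_i(v)\}|\ge J/4\qquad(uv\in E).
\]
To see this, properly color $G$ with $d+1$ colors and give each color a random word in $\{1,2\}^J$. By Hoeffding's inequality this fails with probability at most $(d+1)^2e^{-J/8}<1$. Also choose a map $j\colon V\to[q]$, with $q=2d^3$, that takes different values on distinct vertices at distance at most three.

\medskip\noindent\emph{A partial coloring.}
We work in $\C^{Jq}\otimes\mathcal A^{\otimes K}$, with $K$ chosen below. The first factor carries the uniform trace and has minimal projectors $e_{i,j}$, which we call slots. For every $u$ and $i$, consider the star consisting of $u$ and its neighbors $v$ with $\gamma_i(v)\ne\gamma_i(u)$. Each vertex $v$ of this star gets the color $\gamma_i(v)$ on the entire slot $e_{i,j(u)}$. No conflicts arise, since $G$ is triangle-free and different stars in one slot are disjoint and nonadjacent.

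On each slot $e$ where $v$ is not yet colored, use $K$ further colors, giving color $c\in[K]$ to
\[
e\otimes(1-P_v)^{\otimes(c-1)}\otimes P_v\otimes1^{\otimes(K-c)} .
\]
Equally colored projectors at adjacent vertices are orthogonal. The projector $R_v$ that remains uncolored at $v$ has trace at most $\delta=e^{-\rho K}$. Choose $K=O(\rho^{-1}\ln d)$ such that $4d^2\delta\le1/(Jq)$.

\medskip\noindent\emph{Moving the remainders.}
Embed the algebra in a $\mathrm{II}_1$ factor, preserving the trace. In such a factor projectors of equal trace are equivalent, and the trace of a join is at most the sum of the traces. So for each $u$ and $i$ there are partial isometries $T_u^i$ and $\tilde T_u^i$ with the following properties. The initial projector of $T_u^i$ is the join of $R_u$ and the $R_v$ with $uv\in E$, and that of $\tilde T_u^i$ is $R_u$. Their ranges lie under $e_{i,j(u)}$, are orthogonal to each other, and are orthogonal to $R_w$ for all $w$ at distance at most two from $u$. There is enough room, as $(d+1)\delta+\delta+(d^2+1)\delta\le1/(Jq)$. Define $s_v^0=R_v$ and, for $i\in[J]$,
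\[
s_v^i=\frac12\,T_v^iR_v-\sum_{\substack{u:\ uv\in E\\ \gamma_i(u)\ne\gamma_i(v)}}\frac1{m_{uv}}\,T_u^iR_v+\beta_v^i\,\tilde T_v^i .
\]
The terms have orthogonal ranges and $\frac14+16d/J^2\le1$, so we can choose $\beta_v^i\ge0$ with $(s_v^i)^*s_v^i=R_v$. The range of $s_v^i$ lies in slots with first index $i$ on which $v$ has color $\gamma_i(v)$. In particular, $s_v^0,\dots,s_v^J$ are partial isometries with initial projector $R_v$ and orthogonal ranges.

Let $uv\in E$. By construction $(s_u^i)^*s_v^{i'}=0$ for distinct $i,i'\in\{0,\dots,J\}$. For $i\ge1$, the partial isometries occurring in $s_u^i$ and $s_v^i$ belong to vertices at mutual distance at most three, so distinct ones have orthogonal ranges. As $u$ and $v$ have no common neighbor, only $T_u^i$ and $T_v^i$ can occur in both. Hence $(s_u^i)^*s_v^i$ equals $-R_uR_v/m_{uv}$ if $\gamma_i(u)\ne\gamma_i(v)$, and it is zero otherwise. Therefore
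\begin{equation}\label{eq:cancel}
\sum_{i=0}^J(s_u^i)^*s_v^i=R_uR_v-R_uR_v=0 .
\end{equation}

\medskip\noindent\emph{Completing the coloring.}
Let $\zeta$ be a primitive $(J+1)$th root of unity, and put
\[
w_v^c=\frac1{\sqrt{J+1}}\sum_{i=0}^J\zeta^{ic}s_v^i\qquad(0\le c\le J).
\]
The elements $w_v^c(w_v^c)^*$ are mutually orthogonal projectors with sum $R_v+\sum_{i\ge1}s_v^i(s_v^i)^*$. By~\eqref{eq:cancel} we have $(w_u^c)^*w_v^c=0$ for $uv\in E$. Use these projectors for $J+1$ new colors, and for each $i\ge1$ subtract $s_v^i(s_v^i)^*$ from the projector of color $\gamma_i(v)$ at $v$. The projectors at each vertex now sum to $1$, and equally colored projectors at adjacent vertices are orthogonal. Thus $\chi_{qc}(G)\le K+J+3$.
\end{proof}

\subsection{Random graphs}

If $V$ is split into two sets, then each of $\chi_{qc}$ and $\xtr$ is at most the sum of its values on the two induced subgraphs. For $\chi_{qc}$ one uses disjoint sets of colors, and for $\xtr$ a weighted direct sum.

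\begin{proof}[Proof of Corollary~\ref{cor:regular}]
Fix an integer $g\ge(\ln d)^2$. A.a.s.\ the cycles of length less than $g$ are pairwise disjoint and nonadjacent~\cite{Wor}. Removing one vertex from each deletes a stable set and leaves a graph of girth at least $g$. Theorem~\ref{thm:main} now gives the upper bounds on $\xtr(G)$ and $\chi_{qc}(G)$, and thus the lower bound on $\xi_\infty^{\rm stab}(G)$.

By Friedman's theorem~\cite{Fri}, the least eigenvalue $-\lambda$ of $G$ a.a.s.\ satisfies $\lambda\le2\sqrt d$. By~\cite{Lov} we have $\vartheta(G)\le n\lambda/(d+\lambda)\le2n/\sqrt d$ and $\vartheta(\overline G)\ge n/\vartheta(G)\ge\sqrt d/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ER}]
Let $g=\lfloor\ln n/(4\ln d)\rfloor$, which tends to infinity. Let $U$ be the set of vertices that have degree above $2d$ or lie on a cycle of length less than $g$. The expected size of $U$ is at most $ne^{-d/3}+d^g=o(n/d^4)$, so a.a.s.\ $|U|\le n/d^4$. The probability that some set of $k\le n/d^4$ vertices, $k\geq1$, spans at least $2k$ edges is at most
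\[
\sum_{1\le k\le n/d^4}\Big(\frac{en}{k}\Big)^k\Big(\frac{ekd}{4n}\Big)^{2k}\le\sum_{k\ge1}\Big(\frac2{d^2}\Big)^k=o(1).
\]
So a.a.s.\ $G[U]$ is $3$-degenerate, and hence $4$-colorable. Applying Theorem~\ref{thm:main} to $G-U$ gives the upper bounds; note that $d^{1/\sqrt g}=O(1)$ when $\ln d\le(\ln n)^{1/3}$. The lower bounds follow from the theorem of Coja-Oghlan~\cite{CO} that a.a.s.\ $\vartheta(\overline G)=\Theta(\sqrt d)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AHKS} D.~Avis, J.~Hasegawa, Y.~Kikuchi, and Y.~Sasaki. A quantum protocol to win the graph colouring game on all Hadamard graphs. \emph{IEICE Transactions on Fundamentals}, E89-A(5):1378--1381, 2006.

\bibitem{BKM} J.~Banks, R.~Kleinberg, and C.~Moore. The Lov\'asz theta function for random regular graphs and community detection in the hard regime. \emph{SIAM Journal on Computing}, 48(3), 2019.

\bibitem{BHKKMP} B.~Barak, S.~B. Hopkins, J.~Kelner, P.~K. Kothari, A.~Moitra, and A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM Journal on Computing}, 48(2):687--735, 2019.

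\bibitem{Bol} B.~Bollob\'as. Chromatic number, girth and maximal degree. \emph{Discrete Mathematics}, 24:311--314, 1978.

\bibitem{CMNSW} P.~J. Cameron, A.~Montanaro, M.~W. Newman, S.~Severini, and A.~Winter. On the quantum chromatic number of a graph. \emph{Electronic Journal of Combinatorics}, 14:R81, 2007.

\bibitem{CKLMST} C.~Carlson, A.~Kolla, R.~Li, N.~Mani, B.~Sudakov, and L.~Trevisan. Lower bounds for Max-Cut in $H$-free graphs via semidefinite programming. \emph{SIAM Journal on Discrete Mathematics}, 35(3), 2021.

\bibitem{CM} L.~Ciardo and A.~Mottet. On the quantum chromatic gap II. arXiv:2610.40571, 2026.

\bibitem{CO} A.~Coja-Oghlan. The Lov\'asz number of random graphs. \emph{Combinatorics, Probability and Computing}, 14(4):439--465, 2005.

\bibitem{Fre} G.~N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM Journal on Computing}, 16(6):1004--1022, 1987.

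\bibitem{Fri} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Memoirs of the American Mathematical Society}, 195(910), 2008.

\bibitem{FL} A.~M. Frieze and T.~\L uczak. On the independence and chromatic numbers of random regular graphs. \emph{Journal of Combinatorial Theory, Series B}, 54:123--132, 1992.

\bibitem{GdLL} S.~Gribling, D.~de Laat, and M.~Laurent. Bounds on entanglement dimensions and quantum graph parameters via noncommutative polynomial optimization. \emph{Mathematical Programming}, 170:5--42, 2018.

\bibitem{GMS} A.~Guionnet and E.~Maurel-Segala. Combinatorial aspects of matrix models. \emph{ALEA}, 1:241--279, 2006.

\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383, 2020.

\bibitem{JPRTX} C.~Jones, A.~Potechin, G.~Rajendran, M.~Tulsiani, and J.~Xu. Sum-of-squares lower bounds for sparse independent set. In \emph{Proceedings of FOCS}, 2021.

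\bibitem{Kim} J.~H. Kim. On Brooks' theorem for sparse graphs. \emph{Combinatorics, Probability and Computing}, 4:97--132, 1995.

\bibitem{KPX} P.~K. Kothari, A.~Potechin, and J.~Xu. Sum-of-squares lower bounds for independent set on ultra-sparse random graphs. In \emph{Proceedings of STOC}, 2024.

\bibitem{LEC} A.~Lempel, S.~Even, and I.~Cederbaum. An algorithm for planarity testing of graphs. In \emph{Theory of Graphs (Rome, 1966)}, pages 215--232. Gordon and Breach, 1967.

\bibitem{Lov} L.~Lov\'asz. On the Shannon capacity of a graph. \emph{IEEE Transactions on Information Theory}, 25(1):1--7, 1979.

\bibitem{Luc} T.~\L uczak. The chromatic number of random graphs. \emph{Combinatorica}, 11:45--54, 1991.

\bibitem{MR} L.~Man\v cinska and D.~E. Roberson. Quantum isomorphism is equivalent to equality of homomorphism counts from planar graphs. In \emph{Proceedings of FOCS}, 2020.

\bibitem{PSSTW} V.~I. Paulsen, S.~Severini, D.~Stahlke, I.~G. Todorov, and A.~Winter. Estimating quantum chromatic numbers. \emph{Journal of Functional Analysis}, 270(6):2188--2222, 2016.

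\bibitem{SZ} W.~Slofstra and L.~Zhang. Operator solutions of linear systems and small cancellation. Preprint, 2024.

\bibitem{Tut} W.~T. Tutte. A census of planar maps. \emph{Canadian Journal of Mathematics}, 15:249--271, 1963.

\bibitem{Wor} N.~C. Wormald. Models of random regular graphs. In \emph{Surveys in Combinatorics}, pages 239--298. Cambridge University Press, 1999.

\end{thebibliography}
\end{document}
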